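\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Lie}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\no}{\mathring\nabla}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\grad}{grad}

\title{\bf Almost Calabi-Yau with torsion 6-manifolds with closed torsion and non-zero Euler characteristic}
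\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that every negative multiple of four is the Euler characteristic of a compact simply connected almost Calabi-Yau with torsion 6-manifold whose torsion 3-form is closed and non-zero. These spaces are steady generalized gradient Ricci solitons on manifolds which admit no nowhere vanishing vector field. It follows that compact almost Calabi-Yau with torsion $2n$-manifolds with closed non-zero torsion and non-zero Euler characteristic exist exactly for $n=3$ and $n\ge5$. The proof rests on a surgery theorem which inserts a family of Taub-NUT spaces along a pseudoholomorphic curve of any genus.
\end{abstract}

\tableofcontents

\section{Introduction}

A supersymmetric string background with 3-form flux consists of a Riemannian metric $g$, a 3-form $T$ and a spinor which is parallel for the connection $\nabla=\nabla^g+\frac12T$ \cite{Str,Hull,FI}. In the type II theories $T$ has to be closed. A $2n$-manifold on which $\nabla$ preserves an $SU(n)$-structure is called \emph{almost Calabi-Yau with torsion (ACYT)}. The almost complex structure need not be integrable, and the non-integrable case occurs for target spaces of supersymmetric sigma models \cite{Pap}. For $T=0$ one has the K\"ahler Calabi-Yau manifolds, whose Euler characteristics take many values of both signs.

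For $T\ne0$ and $dT=0$ the known topology is much poorer. In the integrable case these spaces are the pluriclosed CYT, or Bismut Hermitian-Einstein, manifolds. The compact ones carry a non-zero $\nabla$-parallel vector field \cite{GFJS}, so their Euler characteristic $\chi$ vanishes. This applies to the recent examples of Apostolov, Lahdili, Lee and Rochon \cite{ALLR}. Streets \cite{St} studied the topology of such backgrounds systematically. He records $\chi=0$ in the Hermitian case and for $Spin(7)$-structures with closed non-zero torsion. He also proves that a compact steady generalized Ricci soliton with $T\neq0$ has $b_3\neq0$, and is a quotient of $S^3$ or $S^3\times S^1$ in dimensions three and four. A compact homogeneous space with $b_3\ne0$ has $\chi=0$ as well. To our knowledge, no compact steady generalized Ricci soliton with $T\ne0$ and $\chi\ne0$ was known, with or without a parallel spinor.

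Ivanov and Stanchev \cite{IS} considered the non-integrable case in dimension six. They proved that a compact ACYT 6-manifold has $\nabla$-parallel Nijenhuis tensor $N$. If $dT=0$, they showed that it is a steady gradient soliton and that $\theta-df$ is $\nabla$-parallel, where $\theta$ is the Lee form and $f$ the potential. When $N\ne0$ this parallel form can vanish although $T\ne0$. It is therefore natural to ask whether non-integrable structures exist on manifolds which are excluded in the Hermitian theory. Our main result shows that they do.

\begin{thrm}\label{main}
For every even integer $m\ge2$ there is a compact simply connected ACYT 6-manifold $(M,g,J,\Psi)$ with closed non-zero torsion such that
\[
\chi(M)=-2m,\qquad b_2(M)=m+1,\qquad b_3(M)=4m+4 .
\]
It is a steady generalized gradient Ricci soliton with $\theta=df$. The Nijenhuis tensor vanishes nowhere and the holonomy group of the torsion connection is $SU(3)$.
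\end{thrm}

Together with \cite{St}, this decides in which dimensions closed torsion forces $\chi=0$.

\begin{cor}\label{dims}
A compact ACYT $2n$-manifold with closed non-zero torsion and $\chi\ne0$ exists if and only if $n=3$ or $n\ge5$. Six is the least dimension of a compact steady generalized Ricci soliton with $T\ne0$ and $\chi\ne0$.
\end{cor}

The main tool is Theorem~\ref{surg}. We start with an ACYT space with a free circle action, make the orbits short by dividing by a large cyclic group, and insert Taub-NUT spaces along a surface $\Sigma$ in the orbit space. The new manifold has Euler characteristic $\chi(\Sigma)$. We require that $\Sigma$ be fixed by an involution which reverses the circle. This removes all zero modes of the Taub-NUT fibres, so no equation remains to be solved on $\Sigma$. We solve only the second order soliton equation, and then show by a spectral argument that the solution has a parallel spinor. On $S^3\times S^3$ the available surfaces are tori. Surgery along $m$ tori, however, produces a space in which a surface of genus $m+1$ is available for a second surgery.

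The method borrows from several sources. Taub-NUT spaces are glued into collapsed circle bundles in Foscolo's work on K3 surfaces \cite{Fos}. Joyce and Karigiannis \cite{JK} glue a family of gravitational instantons along the fixed set of an involution. Division by a large cyclic group followed by a Hopf twist of the short circle is used for nearly K\"ahler and nearly parallel $G_2$-structures in \cite{NK}. For $T=0$, the link between the Lichnerowicz operator, spinor valued 1-forms and the persistence of parallel spinors goes back to \cite{Wang,DWW}.

\begin{rmrk}
We do not know whether a compact ACYT 6-manifold with closed non-zero torsion can have positive Euler characteristic.
\end{rmrk}

\begin{conv}
Indices refer to orthonormal frames and are summed when repeated. Vectors and 1-forms are identified by the metric. Manifolds are connected unless they are submanifolds.
\end{conv}

\section{Preliminaries}

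In this section we recall the soliton equation and introduce the two linear operators which govern the construction.

\subsection{ACYT spaces and generalized Ricci solitons}

Let $T$ be a closed 3-form on $(M,g)$. Put $\nabla=\nabla^g+\frac12T$ and $\nabla^-=\nabla^g-\frac12T$. We write $R_{ij}=R(e_i,e_j)$ for the curvature of $\nabla$, $R_{ijab}=g(R_{ij}e_a,e_b)$, $Ric_{ia}=R_{kiak}$ and $T^2_{ij}=T_{ikl}T_{jkl}$. Then \cite{Bis,FI,GFS}
\begin{equation}\label{basic}
Ric=Ric^g-\tfrac14T^2-\tfrac12\delta T,\qquad R_{ijab}=R^-_{abij}.
\end{equation}
For a vector field $X$ set
\[
\cR(g,T,X)=2Ric+\Lie_Xg-X\lrcorner T .
\]
A \emph{steady generalized gradient Ricci soliton}, briefly a gradient soliton, is a solution of $\cR(g,T,\grad f)=0$. We use three known facts about compact manifolds.

\begin{itemize}
\item[(F1)] If $\cR(g,T,X)$ is a closed 2-form for some $X$, then $\cR(g,T,\grad f)=0$ for a function $f$, unique up to a constant \cite{OSW}, \cite[Corollary~6.11]{GFS}.
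\item[(F2)] On a gradient soliton $\operatorname{div}\grad f-|df|^2+\frac16T_{ijk}T_{ijk}$ is constant \cite[Proposition~4.33]{GFS}. Integration against $e^{-f}$ shows that the constant is non-negative.
\item[(F3)] An ACYT 6-manifold with $dT=0$ is a gradient soliton, and $\nabla N=0$, $\nabla(\theta-df)=0$ \cite[Sections~4 and~6]{IS}.
\end{itemize}

On a spin 6-manifold let $\Sp$ be the bundle of positive half-spinors. The stabilizer in $Spin(6)=SU(4)$ of a non-zero half-spinor is $SU(3)$. Hence a non-zero $\nabla$-parallel section of $\Sp$ defines an ACYT structure with torsion $T$. Conversely, an ACYT structure determines a spin structure and such a section $\psi_0$, and its automorphisms act on $\Sp$ fixing $\psi_0$.

\subsection{The linearized soliton equation}

Fix $(g,T,X)$. Write a 2-tensor as $\gamma=h-\beta$ with $h$ symmetric and $\beta$ skew-symmetric. Define
\[
W=W'-W'',\qquad W'_j=\nabla^g_kh_{kj}-\tfrac12\nabla^g_jh_{kk},\qquad W''_j=\tfrac12T_{jkl}\beta_{kl},
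\]
\begin{equation}\label{E}
\cE(\gamma)=\cR(g+h,\,T+d\beta,\,X-W)-d\delta\beta ,
\end{equation}
where $\delta$ is taken with respect to $g$. Let $\cL$ be the linearization of $\cE$ at $0$. As in DeTurck's trick, $\cL$ has the principal part of $\nabla^*\nabla$. If $g$ is Ricci flat and $T=0$, $X=0$, then $\cL$ is the Lichnerowicz Laplacian $\Delta_L$.

Let $D$ be the connection on $T^*M\otimes TM$, and on $T^*M\otimes\Sp$, which is $\nabla^-$ on the first factor and $\nabla$ on the second. The next formula is essentially known \cite{Lee}. We check it in our gauge.

\begin{lemma}\label{group}
On a compact Lie group with bi-invariant metric, $T=-[\cdot,\cdot]$ and $X=0$, one has $\cL=D^*D$.
\end{lemma}

\begin{proof}
Here $\nabla^gT=0$. Put $(\Pi\gamma)_{ij}=T_{ika}T_{jla}\gamma_{kl}$. Then $\Delta_L\gamma=-\nabla^g_k\nabla^g_k\gamma+\frac14(T^2\gamma+\gamma T^2)-\frac12\Pi\gamma$, and this is the Hodge Laplacian on 2-forms. The variations in the direction $(h,d\beta)$ are
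\begin{align*}
(2Ric^g)^{\cdot}&=\Delta_Lh+\Lie_{W'}g,\\
(\tfrac12T^2)^{\cdot}_{ij}&=(\Lie_{W''}g-\Pi h)_{ij}+T_{ikl}\nabla^g_k\beta_{lj}+T_{jkl}\nabla^g_k\beta_{li},\\
(\delta T)^{\cdot}_{ij}&=(\delta d\beta+W'\lrcorner T)_{ij}-T_{ikl}\nabla^g_kh_{lj}+T_{jkl}\nabla^g_kh_{il}.
\end{align*}
The Jacobi identity gives $W''\lrcorner T=\Pi\beta$. Therefore
\[
(\cL\gamma)_{ij}=(\Delta_L\gamma+\Pi\gamma)_{ij}+T_{ikl}\nabla^g_k\gamma_{lj}-T_{jkl}\nabla^g_k\gamma_{il}.
\]
Expanding $-D_kD_k\gamma$ with $D_k\gamma_{ij}=\nabla^g_k\gamma_{ij}+\frac12T_{kil}\gamma_{lj}-\frac12T_{kjl}\gamma_{il}$ gives the same expression.
\end{proof}

\subsection{A curvature identity for spinors}

For a spinor $\psi$ and a spinor valued 1-form $\zeta$ put
\[
\Box\psi=\nabla^*\nabla\psi+\nabla_X\psi,\qquad (\cP\zeta)_i=(D^*D\zeta+D_X\zeta)_i+2R_{ki}\zeta_k .
\]
The following lemma expresses the Yang-Mills equation for $\nabla$, which is known from \cite{BdR}.

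\begin{lemma}\label{comm}
On a gradient soliton, with $X=\grad f$, one has $\cP(\nabla\psi)=\nabla(\Box\psi)$ for every spinor $\psi$.
\end{lemma}

\begin{proof}
Let $\no$ act by $\nabla^g$ on form indices and by $\nabla$ on spinors and endomorphisms. For $\zeta=\nabla\psi$ we have $\no_k\zeta_i-\no_i\zeta_k=R_{ki}\psi$, and commuting derivatives gives
\[
(\no^*\no\zeta+\no_X\zeta)_i=\nabla_i\Box\psi-(Ric^g+\nabla^gdf)_{ik}\zeta_k-2R_{ki}\zeta_k-(\no_kR_{ki}-f_kR_{ki})\psi .
\]
Since $D_k\zeta_i=\no_k\zeta_i+\frac12T_{kil}\zeta_l$ and $\delta T=-X\lrcorner T$, replacing $\no$ by $D$ on the left adds $\frac14T^2_{ik}\zeta_k-\frac12T_{kil}R_{kl}\psi$. As $Ric^g+\nabla^gdf=\frac14T^2$, it remains to show that
\begin{equation}\label{YM}
\no_kR_{ki}+\tfrac12T_{kil}R_{kl}=f_kR_{ki}.
\end{equation}
By \eqref{basic}, the second Bianchi identity of $\nabla^-$ says that the cyclic sum over $c,a,b$ of
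\[
\nabla^g_cR_{kiab}+\tfrac12T_{ckl}R_{liab}+\tfrac12T_{cil}R_{klab}
\]
vanishes. Contract $c$ with $k$. The $ab$-component of the left side of \eqref{YM} then equals $-g\big((d^{\nabla^-}\!A)(e_a,e_b),e_i\big)$, where $A(e_b)=Ric_{ib}e_i$. The soliton equation reads $A=-\nabla^-\grad f$. So this component is $f_kR^-_{abki}=f_kR_{kiab}$.
\end{proof}

\begin{dfn}
Let $G$ be a compact group of automorphisms of a compact ACYT 6-manifold $M$ with $dT=0$. We call $M$ \emph{$G$-nondegenerate} if $\cL$ and $\cP$, formed with $X=\grad f$, are injective on $G$-invariant sections.
\end{dfn}

\section{The Taub-NUT space}

Let $x:Y=\R^4\to\R^3$ be the Hopf map and $r=|x|$. Let $K$ generate the Hopf action with period $2\pi$. Let $\vartheta$ be the standard connection form, so that $\vartheta(K)=1$ and $d\vartheta$ is half the area form of $S^2$. The Taub-NUT metric \cite{GH} is
\[
g_Y=U|dx|^2+U^{-1}\vartheta^2,\qquad U=1+\frac1{2r},\qquad d\vartheta=-*_{\R^3}dU .
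\]
It is smooth and hyperk\"ahler. In the frame $e^0=U^{-1/2}\vartheta$, $e^a=U^{1/2}dx^a$ the K\"ahler forms are the self-dual forms $e^0\wedge e^a+e^b\wedge e^c$. So the half-spinor bundle $S^+$ of $Y$ is trivialized by parallel sections, which are constant in this frame.

Let $\iota$ be an isometry of $Y$ which covers $x\mapsto-x$ and satisfies $\iota^*\vartheta=-\vartheta$. It preserves the K\"ahler forms. We lift it to spinors so that it fixes the parallel sections of $S^+$.

\begin{prop}\label{TN}
Let $u$ solve $\cL u=0$ or $\cP u=0$ on $Y\times\R^2$, with $T=0$ and $X=0$. If $u$ is invariant under $\iota\times\mathrm{id}$ and $|u|\le C(1+r)^{-1/2}$, then $u=0$.
\end{prop}

\begin{proof}
Elliptic estimates on balls of radius comparable with $1+r$, with the circle unwrapped for large $r$, give $|\nabla^ju|\le C_j(1+r)^{-1/2-j}$.

Note first that a section $v$ with $\nabla^*\nabla v=0$ and $|v|\le C(1+r)^{-1/2}$ vanishes. Indeed, after translating in $\R^2$ and passing to a limit, the subharmonic function $|v|^2$ attains its supremum, and is therefore constant.

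After complexification, both $T(Y\times\R^2)=S^+\otimes S^-\oplus\C^2$ and $\Sp=S^+\oplus S^-$ are parallel and $\iota$-equivariant sums of trivial line bundles and copies of $S^-$. Both operators have the form $\nabla^*\nabla u_i+2R_{ki}u_k$. The curvature term is built from the action of the holonomy algebra on each of the two factors. So it vanishes on every summand with a trivial factor, and it is the same on all summands $S^-\otimes S^-=\C\oplus\Lambda^-$. There the operator is the Hodge Laplacian, because this is so for $\Delta_L$.

It therefore suffices to treat an $\iota$-invariant section $\omega$ of $\Lambda^-Y$ with $(\Delta_Y+\Delta_{\R^2})\omega=0$. Since $Y$ is Ricci flat, $v=\delta_Y\omega$ satisfies $\nabla^*\nabla v=0$, hence $v=0$. Thus $\omega$ is closed on each slice $Y\times\{pt\}$. Fix a slice and decompose $\omega$ into Fourier modes, $\Lie_K\omega_n=in\,\omega_n$.

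Let $n\neq0$. The bounds $|\Lie_K^j\omega|\le C_j(1+r)^{-1/2-j}$ show that $\omega_n$ decays faster than any power of $r$. As $in\,\omega_n=d(K\lrcorner\omega_n)$, Stokes' theorem gives $\int|\omega_n|^2=-\int\omega_n\wedge\bar\omega_n=0$.

For $n=0$ we have $K\lrcorner\omega_0=d\phi$ with $\phi$ smooth and invariant on $Y$, and $\omega_0=\vartheta\wedge d\phi-U*_{\R^3}d\phi$. The equation $d\omega_0=0$ says that $U\phi$ is harmonic on $\R^3\setminus0$. This function is $O(r^{-1})$ at $0$ and $O(r^{1/2})$ at infinity, so $\phi$ is radial. Since $\iota$ preserves $\omega_0$ and reverses $K$, we also have $\iota^*d\phi=-d\phi$. Hence $d\phi=0$.
\end{proof}

\section{Taub-NUT surgery on ACYT 6-manifolds}

Let $(M,g,J,\Psi)$ be a compact ACYT 6-manifold with $dT=0$ and potential $f$. Let $G$ be a compact group of automorphisms of the $SU(3)$-structure. We make the following assumptions.

\begin{itemize}
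\item[(A1)] $G$ has a normal circle subgroup $S$ which acts freely, and $B=M/S$ is simply connected. We denote by $K$ the generator of period $2\pi$ and write $a_*K=\sgn(a)K$ for $a\in G$.
\item[(A2)] $\Sigma\subset B$ is a closed embedded surface whose components are permuted transitively by $G$. Each of them is a component of the fixed set of an involution of $B$ induced by some $\sigma\in G$ with $\sgn(\sigma)=-1$.
\item[(A3)] There is a class $e\in H^2(B\setminus\Sigma;\Z)$ which takes the values $\pm1$ on the small 2-spheres linking $\Sigma$ and satisfies $a^*e=\sgn(a)e$ for all $a\in G$.
\end{itemize}

Let $\nu$ be the normal bundle of $\Sigma$ and $r$ the distance to $\Sigma$. The element $\sigma$ acts as a reflection on each orbit over its component of $\Sigma$. At a fixed point its differential is $+1$ on the horizontal lift of $T\Sigma$ and $-1$ on $\R K\oplus\nu$. So both spaces are $J$-invariant, and $J$ orients $\Sigma$ and $\nu$. The group $G$ preserves the orientation of $\Sigma$ and multiplies that of $\nu$ by $\sgn$. Replacing $e$ by $-e$ if necessary, we assume that $e$ is $+1$ on the oriented linking spheres.

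Write $g=g_B+\ell^2\eta^2$, where $\ell=|K|$ and $\eta$ is the connection form. Near $\Sigma$, the circle bundle with class $e$ is the fibrewise Hopf map $E\setminus0\to\nu\setminus0$ of a Hermitian bundle $E$ of rank two with $\mathfrak{su}(E)=\nu$. Call a connection on it \emph{standard} if it comes from a unitary connection on $E$ which induces the normal connection. The curvature of a standard connection is half the curvature of the vertical tangent bundle of the unit sphere bundle of $\nu$, plus a form pulled back from $\Sigma$. Averaging with the character $\sgn$ preserves this shape. So there is a connection, standard near $\Sigma$, whose curvature $\Omega\in2\pi e$ satisfies $a^*\Omega=\sgn(a)\Omega$.

For an integer $p\ge1$ put $\ep=1/p$. Tensor this bundle with $M/\Z_p$. The result is a circle bundle over $B\setminus\Sigma$ with a connection form $p\,\eta_p$, where
\[
d\eta_p=d\eta+\ep\Omega .
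\]
Near $\Sigma$ it is the complement of the zero section in a twist $E_p$ of $E$ by a line bundle. Adding the zero section gives a closed 6-manifold $M_p\supset\Sigma$.

Let $G_p$ be the group of all bundle maps which cover some $a\in G/S$ and multiply $\eta_p$ by $\sgn(a)$. Since $B\setminus\Sigma$ is simply connected, $G_p$ is a compact extension of $G/S$ by a circle. It acts on $E_p$ by unitary and anti-unitary maps, hence smoothly on $M_p$. The fixed set of the circle is $\Sigma$. An orbit generates $\pi_1(M_p\setminus\Sigma)$ and is contractible in $M_p$. Therefore
\begin{equation}\label{top}
\pi_1(M_p)=1,\qquad\chi(M_p)=\chi(\Sigma).
\end{equation}

\begin{thrm}\label{surg}
Assume (A1)--(A3), and let $M$ be $G$-nondegenerate with $T\neq0$. For all large $p$ the manifold $M_p$ has a $G_p$-invariant ACYT structure with closed non-zero torsion and non-abelian holonomy. This structure is $G'$-nondegenerate for every closed subgroup $G'\subset G_p$ which maps onto $G/S$.
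\end{thrm}

The subgroup $G'$ need not contain the circle. This will allow us to apply the theorem twice.

\subsection{The approximate soliton}

Write $T=\eta\wedge\Phi+\Theta$ with forms $\Phi,\Theta$ on $B$, so that $d\Phi=0$ and $d\eta\wedge\Phi+d\Theta=0$. The forms $d\eta$ and $\Phi$ change sign under $\sigma$, so they pull back to zero on $\Sigma$.

In particular $\eta$ is flat over $\Sigma$, and the line bundle which twists $E$ into $E_p$ is flat. Using radial parallel transport we can write, on a fixed tube $r<4r_0$,
\[
\eta_p=\ep\vartheta+\eta' .
\]
Here $\vartheta$ is the standard connection form of $E_p$, and $\eta'$ is a smooth 1-form on the tube which vanishes along $\Sigma$ and does not depend on $p$. The bundles $E_p$ have local frames in which the connection coefficients are bounded independently of $p$.

Let $\ell_0=\ell|_\Sigma$, $U=1+\ep\ell_0/2r$, and let $g_\nu$ be the fibre metric of $\nu$, extended by the normal connection. Put
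\[
g^0=g_\Sigma+g_\nu+(\ep\ell_0\vartheta)^2,\qquad
g^{Y}=g_\Sigma+Ug_\nu+U^{-1}(\ep\ell_0\vartheta)^2,\qquad
g^1=g_B+\ell^2\eta_p^2 .
\]
The metric $g^Y$ is smooth across $\Sigma$, and its fibres are pieces of $(Y,\ep^2\ell_0^2g_Y)$. Fix a cut-off function $\lambda$ which is $0$ on $(-\infty,2]$ and $1$ on $[3,\infty)$, and put $\lambda_s=\lambda(r/s)$. Define
\[
\hat g=g^0+(1-\lambda_{r_0})(g^Y-g^0)+\lambda_\ep(g^1-g^0)
\]
on the tube, and $\hat g=g^1$ outside it. Let $\hat X$ be the $\eta_p$-horizontal lift of $\lambda_\ep\grad_Bf$.

We turn to the torsion. The radial homotopy operator gives smooth forms $\varphi,\tau$ on the tube which vanish along $\Sigma$ and satisfy $d\varphi=\Phi$, $d\tau=\Theta+d\eta\wedge\varphi$. The closed 4-form $\Omega\wedge\Phi-d\big((1-\lambda_{r_0})\Omega\wedge\varphi\big)$ vanishes near $\Sigma$. Since $H^4(B;\R)=0$ and $H^3(\Sigma;\R)=0$, it has a primitive which vanishes near $\Sigma$. After averaging we obtain an invariant 3-form $\Upsilon$ on $B\setminus\Sigma$ with $d\Upsilon=\Omega\wedge\Phi$ and $\Upsilon=\Omega\wedge\varphi$ near $\Sigma$. Put
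\[
\hat T=\eta_p\wedge\Phi+\Theta-\ep\Upsilon\quad(r\ge3\ep),\qquad
\hat T=d\big(\lambda_\ep(\tau-\eta_p\wedge\varphi)\big)\quad(r\le4\ep).
\]
For large $p$ the two formulas agree on the overlap. The form $\hat T$ is closed, and $\hat g,\hat T,\hat X$ are $G_p$-invariant.

Modify $r$ outside the tube to a smooth positive invariant function, and put $\rho=(r^2+\ep^2)^{1/2}$. Around each point of $M_p$ take a chart whose radius is a small fixed multiple of $\rho$. Where $r\ge\ep$ we unwrap the short circle, so that the chart is only an immersion. In these charts $\rho^{-2}\hat g$ has bounded geometry, uniformly in $p$. We write $u=O(w)$ if $\rho^j|(\nabla^{\hat g})^ju|\le C_jw$ for all $j$, with $C_j$ independent of $p$. Let $|u|_k$ be the scale invariant local $C^{k,1/2}$ norm in these charts, and
\[
\|u\|_k=\sup_{M_p}\,(\rho/\ep)^{1/2}|u|_k .
\]

\begin{lemma}\label{error}
We have $\hat T=O(1)$, $\hat X=O(1)$ and $\cR(\hat g,\hat T,\hat X)=O(\ep\rho^{-2})$. In particular $\|\rho^2\cR(\hat g,\hat T,\hat X)\|_0\le C\ep^{1/2}$.
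\end{lemma}

\begin{proof}
The first two bounds follow from $\varphi,\tau=O(r)$ and $\Omega=O(r^{-2})$ on $r\ge\ep$. For $r\le3\ep$, freezing the coefficients at a point of $\Sigma$ changes $\hat g$ by $O(\ep)$ and gives the Ricci flat metric of $Y\times\R^2$, suitably scaled. So every term of $\cR$ is $O(\ep^{-1})$ there.

For $r\ge3\ep$, identify a chart of $M_p$ with one of $M$ so that $\eta_p=\eta+\ep\alpha$, where $d\alpha=\Omega$ and $\alpha=O(\rho^{-1})$. Then $\hat g-g$, $\hat T-T$ and $\hat X-\grad f$ are $O(\ep/\rho)$. Since $\cR(g,T,\grad f)=0$, it suffices to prove $Ric^{\hat g}-Ric^g=O(\ep\rho^{-2})$. This is clear for $r\ge2r_0$. For $r\le2r_0$, freezing the coefficients gives
\[
g=g_\flat+O(\rho),\qquad\hat g=g+q+O(\ep),\qquad q=O(\ep/\rho),
\]
where $g_\flat$ is flat and $g_\flat+q$ is a scaled metric of $Y\times\R^2$. Both $g_\flat$ and $g_\flat+q$ are Ricci flat. Hence the difference of the Ricci tensors is $O\big(\rho^{-2}(\rho\cdot\ep/\rho+\ep)\big)$.
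\end{proof}

The form $\eta_p$ identifies $T(M_p\setminus\Sigma)$ with the pull-back of $\R\oplus TB=TM/S$. The $SU(3)$-structure of $M$ descends to this bundle. This gives $M_p\setminus\Sigma$ a spin structure with an action of $G_p$. Both extend over $\Sigma$, which has codimension four. Orthonormal frames, and hence spinors, of different metrics on this bundle are identified by the positive symmetric square root.

\subsection{The linear estimate}

Call a family of smooth $G_p$-invariant triples $(g_p,T_p,X_p)$ \emph{close to the model} if
\begin{equation}\label{close}
\sup_{M_p}\big(|g_p-\hat g|_2+\rho|T_p-\hat T|_1+\rho|X_p-\hat X|_1\big)\longrightarrow0\qquad(p\to\infty).
\end{equation}

\begin{prop}\label{lin}
Let $\mathcal A_p$ be the operator $\cL$ or $\cP$ of a family close to the model. There is a constant $C$ such that, for all large $p$,
\[
\|u\|_2\le C\|\rho^2\mathcal A_pu\|_0
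\]
whenever $u$ is invariant under a subgroup of $G_p$ which maps onto $G/S$.
\end{prop}

\begin{proof}
Otherwise there are such sections $u_p$, for a sequence $p\to\infty$, with $\|u_p\|_2=1$ and $\|\rho^2\mathcal A_pu_p\|_0\to0$. By the Schauder estimates in our charts there are points $o_p$ at which $(\rho/\ep)^{1/2}|u_p|\ge c>0$. Put $\rho_p=\rho(o_p)$. Rescale distances by $\rho_p^{-1}$, and normalize $u_p$ to have norm one at $o_p$. Then $|u_p|_2\le C(\rho_p/\rho)^{1/2}$. A subsequence converges locally in $C^2$ to a solution $u\ne0$ of a limit equation. After passing to a further subsequence there are three cases.

\emph{Case 1: $\rho_p$ is bounded below.} Here we omit the rescaling. On the unwrapped charts the data converge to those of $M$. The sections $u_p$ are periodic along the fibres with period $2\pi\ep\to0$, so $u$ is constant along the fibres. Thus $u$ is an $S$-invariant section on the complement in $M$ of the preimage of $\Sigma$. It is $G$-invariant because the subgroups map onto $G/S$. The removed set has codimension three and $|u|\le Cr^{-1/2}$. Cutting off a test section at distance $s$ therefore produces an error at most $Cs^{3-2-1/2}$, so $u$ is a weak solution on all of $M$. Hence it is smooth, which contradicts the $G$-nondegeneracy.

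\emph{Case 2: $\rho_p\to0$ and $\rho_p/\ep\to\infty$.} Again $u$ is constant along the fibres. Its components in a constant frame of $\R\oplus TB$ are harmonic functions on $\R^2\times(\R^3\setminus0)$, bounded by $Cr^{-1/2}$. As in Case 1 they are harmonic on $\R^5$. The mean value property on large balls gives $u=0$.

\emph{Case 3: $\rho_p/\ep$ is bounded.} Up to scale the limit space is $Y\times\R^2$, with $T=0$ and $X=0$, and $|u|\le C(1+r)^{-1/2}$. Each subgroup contains a lift of the element $\sigma$ belonging to the nearby component of $\Sigma$. These lifts are parallel anti-unitary maps of $E_p$, so they subconverge to an isometry $\iota\times\mathrm{id}$ which preserves $u$.

We check that the limit action on spinors is the one used in Proposition~\ref{TN}. By our choice of the sign of $e$, the frame $e^0,\dots,e^3$ corresponds to a frame of $\R K\oplus\nu$ with the orientation of $J$. In this frame $\sigma$ acts by the element of $Spin(4)$ which covers $-1$ and fixes $\psi_0$. The spinor $\psi_0$ is annihilated by $\Lambda^-=\mathfrak{su}(2)\subset\mathfrak{su}(3)$, so it lies in $S^+$. Hence that element is $+1$ on $S^+$, as required. Proposition~\ref{TN} now gives $u=0$.
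\end{proof}

\subsection{Proof of Theorem~\ref{surg}}

\emph{Step 1: the soliton.} Form the operator \eqref{E} with the background $(\hat g,\hat T,\hat X)$, and write $\cE(\gamma)=\cE(0)+\cL\gamma+\mathcal Q(\gamma)$. On $G_p$-invariant tensors $\cL$ has index zero, since it differs from $\nabla^*\nabla+1$ by an invariant operator of lower order. By Proposition~\ref{lin}, $\rho^2\cL$ has a uniformly bounded inverse. In the rescaled charts $\rho^2\cE$ is a smooth function of the 2-jet of $\gamma$ with uniform bounds. Since $\rho\ge\ep$, it follows that for small $\gamma,\gamma'$
\[
\|\rho^2(\mathcal Q(\gamma)-\mathcal Q(\gamma'))\|_0\le C(\|\gamma\|_2+\|\gamma'\|_2)\|\gamma-\gamma'\|_2 .
\]
Lemma~\ref{error} and the contraction principle give an invariant solution of $\cE(\gamma)=0$ with $\|\gamma\|_2\le C\ep^{1/2}$. It is smooth by elliptic regularity. The family
\[
g_p=\hat g+h,\qquad T_p=\hat T+d\beta,\qquad X_p=\hat X-W
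\]
is close to the model, and $\cR(g_p,T_p,X_p)=d\delta\beta$. By (F1), $(g_p,T_p)$ is a gradient soliton with an invariant potential $f_p$.

\emph{Step 2: the family $(g_p,T_p,\grad f_p)$ is also close to the model.} The vector field $Z_p=\grad f_p-X_p$ is Killing. By elliptic estimates it suffices to show that $\rho|Z_p|\to0$ uniformly. From (F2) we get
\[
\rho^2|df_p|^2\le\rho^2\big(\operatorname{div}X_p+\tfrac16(T_p)_{ijk}(T_p)_{ijk}\big)\le C\rho+o(1).
\]
So $\rho|Z_p|$ is small where $\rho$ is small and $p$ is large. On compact subsets of $B\setminus\Sigma$ the functions $f_p$ subconverge in $C^2$, modulo constants. Any limit $f_\infty$ has the same Hessian on $M$ as $f$. Then $f_\infty-f$ has parallel gradient, so it is bounded and harmonic off a submanifold of codimension three, and hence constant. Thus $Z_p\to0$ on these compact sets as well.

From now on we take $X=\grad f_p$. Proposition~\ref{lin} applies to the resulting operators $\cL$ and $\cP$.

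\emph{Step 3: the parallel spinor.} The operator $\Box$ is self-adjoint and non-negative for the weight $e^{-f_p}$. Let $\mu_p$ be its least eigenvalue on $G_p$-invariant sections of $\Sp$, with eigenspinor $\psi_p$. For fixed small $s>0$, the spinor $\lambda_s\psi_0$ defines an invariant section on $M_p$. As $p\to\infty$, its Rayleigh quotient tends to
\[
\int_M|d\lambda_s|^2e^{-f}\Big/\int_M\lambda_s^2e^{-f}\le Cs .
\]
Hence $\mu_p\to0$. Lemma~\ref{comm} gives $\cP(\nabla\psi_p)=\mu_p\nabla\psi_p$, and Proposition~\ref{lin} yields
\[
\|\nabla\psi_p\|_2\le C\mu_p\|\nabla\psi_p\|_0 .
\]
Therefore $\nabla\psi_p=0$ for large $p$. This spinor defines a $G_p$-invariant ACYT structure with the closed torsion $T_p$.

\emph{Step 4.} The $G'$-nondegeneracy is Proposition~\ref{lin}. Away from $\Sigma$ we have $T_p\to T$, so $T_p\ne0$. Near $\Sigma$ the rescaled curvature of $\nabla$ converges to that of $Y\times\R^2$. Where the curvature of $Y$ is non-zero, it is a trace-free symmetric endomorphism of $\Lambda^-=\mathfrak{su}(2)$ and so has rank at least two. Hence two curvature endomorphisms of $\nabla$ fail to commute for large $p$. \qed

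\section{Two surgeries on \texorpdfstring{$S^3\times S^3$}{S3 x S3}}

Fix an even integer $m\ge2$.

\subsection{Surgery along tori}

Let $M=S^3\times S^3\subset\C^2\times\C^2$ have coordinates $(x,y)$. Identify it with $Sp(1)\times Sp(1)$ by $u=x_1+x_2j$, $v=y_1+jy_2$. The splitting $\operatorname{Im}\mathbb H\oplus\operatorname{Im}\mathbb H=\R^3\otimes\C$ defines a left-invariant $SU(3)$-structure. It is parallel for the flat connection with the closed torsion $T=-[\cdot,\cdot]$, and $f$ is constant. Since $SO(3)\subset SU(3)$, every map $(u,v)\mapsto(auc,bvc)$ preserves it.

Let $G$ be the compact group generated by the following maps of this form, where $O$ is the real rotation by $\pi/m$:
\[
\begin{array}{lll}
S:&(e^{it}x,\ y)&=(e^{it}u,\ v),\\
S':&(e^{is}x_1,e^{-is}x_2,\ e^{is}y)&=(ue^{is},\ ve^{is}),\\
\varrho:&(x,\ Oy)&=(u,\ e^{j\pi/m}v),\\
\sigma:&(\bar x_2,\bar x_1,\ y_1,-y_2)&=(kui,\ -ivi),\\
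\kappa:&(\bar x,\ \bar y)&=(-juj,\ -jvj).
\end{array}
\]

\begin{lemma}
$M$ is $G$-nondegenerate.
\end{lemma}

\begin{proof}
By Lemma~\ref{group} and $R=0$, both operators equal $D^*D$. Their kernels are spanned by products of right-invariant 1-forms with left-invariant vectors or spinors. A left translation acts there by the adjoint representation on the first factor alone. The group $G$ contains the left translations by $(e^{it},1)$, $(1,e^{j\pi/m})$ and $(k,-i)$. These fix no non-zero vector of the Lie algebra.
\end{proof}

Let $P$ be the real homogeneous polynomial which equals $\operatorname{Im}(y_1+iy_2)^m$ for real $y$. It has $m$ distinct real linear factors, and $P(Oy)=P(y_1,-y_2)=-P(y)$. On $B=M/S=\C P^1\times S^3$ the map
\[
\big(|x_1|^2-|x_2|^2,\ P(y)\big):B\to\R\times\C
\]
vanishes transversally along a union $\Sigma$ of $m$ tori. They are permuted cyclically by $\varrho$, and the torus with $y_2=0$ is the fixed set of $\sigma$. So (A1) and (A2) hold. To obtain (A3) we pull back the Hopf bundle. Let
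\[
\cZ=\big\{(x,y,z)\in M\times\C^2:\ |z_1|^2-|z_2|^2=|x_1|^2-|x_2|^2,\ \ 2z_1z_2=P(y)\big\},
\]
with the Hopf action $(e^{i\phi}z_1,e^{-i\phi}z_2)$. Lift the generators to $\cZ$ by
\[
S':z\mapsto e^{ims/2}z,\qquad\varrho:z\mapsto(z_1,-z_2),\qquad\sigma:z\mapsto(z_2,-z_1),\qquad\kappa:z\mapsto\bar z .
\]
The first two commute with the Hopf action and the last two reverse it. This gives (A3).

Apply Theorem~\ref{surg} with a large \emph{even} $p$, which we now fix, and put $M'=M_p$. For a suitable sign, the quotient of $\cZ$ by
\begin{equation}\label{U1}
(x,y,z)\mapsto(e^{it}x,\ y,\ e^{\pm ipt}z_1,\ e^{\mp ipt}z_2)
\end{equation}
is the same circle bundle over $B\setminus\Sigma$ as $M'$, with the fibres over $\Sigma$ collapsed. The lifts above and the Hopf action generate a compact group. This group preserves some connection up to sign, and by adding a 1-form with the same invariance we can make its curvature $p\,d\eta+\Omega$. Over the simply connected space $B\setminus\Sigma$ a connection is determined up to isomorphism by its curvature. So the quotient of $\cZ$, with this group, is equivariantly homeomorphic to $(M',G_p)$. We use this model for all topological arguments.

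Let $G'\subset G_p$ be generated by the lifts of $S',\varrho,\sigma,\kappa$. It is compact and maps onto $G/S$, so $M'$ is $G'$-nondegenerate.

\subsection{Surgery along a surface of genus \texorpdfstring{$m+1$}{m+1}}

We verify (A1)--(A3) for $(M',G',S')$. The circle $S'$ acts freely, because it does so on $y$. It commutes with $\varrho$ and $\sigma$ and is reversed by $\kappa$. The quotient $B'=M'/S'=\cZ/\mathbb T^2$ is simply connected by \eqref{top}. Here the torus $\mathbb T^2$ is generated by \eqref{U1} and $S'$, and acts freely. This is (A1). The next lemma gives (A2).

\begin{lemma}\label{genus}
The fixed set $\Sigma'$ of $\kappa$ in $B'$ is a connected $G'$-invariant surface with $\chi(\Sigma')=-2m$.
\end{lemma}

\begin{proof}
If $\kappa w=tw$ with $w\in\cZ$ and $t\in\mathbb T^2$, then $t^{1/2}w$ is real. So $\Sigma'$ is the quotient of the set of real points
\[
\cZ_\R=\big\{(x,y,z)\in S^1\times S^1\times\R^2:\ (z_1+iz_2)^2=x_1^2-x_2^2+iP(y)\big\}
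\]
by the free action of $\Z_2^2\subset\mathbb T^2$. Now $\cZ_\R$ is a double cover of a torus, branched at $4\cdot2m$ points. It is connected and $\chi(\cZ_\R)=-8m$. Finally, $\varrho$ and $\sigma$ commute with $\kappa$.
\end{proof}

Put $\xi=x_1(\bar y_1,\bar y_2)+x_2(y_2,-y_1)$. Then $(\xi,y)$ are coordinates on $S^3\times S^3$. The circle $S'$ fixes $\xi$, and \eqref{U1} multiplies it by $e^{it}$. Moreover
\[
\varrho\xi=O\xi,\qquad\sigma\xi=-(\bar\xi_2,\bar\xi_1),\qquad\kappa\xi=\bar\xi .
\]
The map $\pi=([\xi],[y]):B'\to Q=\C P^1\times\C P^1$ is the orbit map of the Hopf action. This action is free except for its fixed set $\{z=0\}$. The fixed set lies over a union $L$ of $m$ disjoint circles, which are permuted cyclically by $\varrho$.

\begin{lemma}\label{H2}
We have $b_2(B')=m+1$, and $\kappa$ acts by $-1$ on the $\varrho$-invariant classes in $H^2(B';\Q)$.
\end{lemma}

\begin{proof}
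Removing the fixed set, which has codimension four, does not change $H^2(B')$. By the Gysin sequence, $H^2(B';\Q)$ is the quotient of $H^2(Q\setminus L;\Q)$ by the Euler class. Evaluation on the linking spheres gives an exact sequence
\[
0\to H^2(Q;\Q)\to H^2(Q\setminus L;\Q)\to\Q^m\to0 .
\]
The image of the Euler class has entries $\pm1$ and spans the $\varrho$-invariant part of $\Q^m$. So $b_2(B')=m+1$, and the $\varrho$-invariant classes come from $Q$, where $\kappa$ acts by $-1$.
\end{proof}

\begin{lemma}\label{A3}
The pair $(B',\Sigma')$ satisfies (A3).
\end{lemma}

\begin{proof}
The group $G'$ preserves the orientation of $\Sigma'$ given by $J$, and multiplies the orientation of $B'$ by $\sgn$. By Lefschetz duality it suffices to find $w\in H_3(B',\Sigma';\Z)$ with $\partial w=[\Sigma']$ which is invariant under $\varrho$, $\sigma$ and $\kappa$.

Let $\mathbb D\subset\C P^1$ be the closed hemisphere with centre $o=[1:i]$ and boundary $\R P^1$. Identify it with the flat unit disc by orthogonal projection. The sets
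\[
A=\pi^{-1}(\mathbb D\times\R P^1)\supset\Sigma',\qquad A_0=\pi^{-1}(\{o\}\times\R P^1)
\]
are invariant under $\varrho$ and $\sigma$. For real $y$, the function $|x_1|^2-|x_2|^2=l(d,y)$ is linear in $d=[\xi]\in\mathbb D$. Choose a unit section $\xi(d)$ over $\mathbb D$. Each point of $A$ can be written as
\[
[\xi(d),\,y,\,e^{i\phi}z_1,\,e^{-i\phi}z_2],\qquad y,z\text{ real},\quad(z_1+iz_2)^2=l(d,y)+iP(y).
\]
Shrink $d$ linearly to $0$, keeping $y$ and $\phi$ and moving the square root continuously. This is a deformation retraction of $A$ onto $A_0$. The space $A_0$ is a closed chain of $m$ two-spheres, one over each arc of $\R P^1$ between consecutive roots of $P$. Hence $H_2(A)=\Z^m$ and $H_3(A)=0$.

We claim that $[\Sigma']=2c$ for some $c\in H_2(A)$. Fix a real $y$ with $P(y)\ne0$. On $\partial\mathbb D$ we have $\xi(d)=e^{it}\xi$ with $\xi$ real, and $t$ changes by $\pm\pi$ when $d$ runs once around. Since $p$ is even, \eqref{U1} shows that the part of $\Sigma'$ over $[y]$ consists of two closed curves. After the retraction each of them winds $p/2$ times around the circle $\pi^{-1}(o,[y])$. So the coefficient of $[\Sigma']$ on each sphere is $\pm\frac p2\pm\frac p2$, which is even.

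The class $c$ is invariant under $\varrho$ and $\sigma$, and $\varrho$ permutes the spheres cyclically. The solid torus $\pi^{-1}(\{o\}\times\operatorname{int}\mathbb D)$ defines a $\varrho$-invariant class in $H_3(B',A)$, whose boundary has coefficient $\pm1$ on each sphere. So an integer multiple $w_0$ of this class has $\partial w_0=c$. Both $\sigma^2$ and $\sigma^{-1}\varrho\sigma\varrho$ are the map $z\mapsto-z$. This map belongs to the Hopf circle, so it acts trivially on $H_3(B',A)$. Therefore $w_0+\sigma w_0$ is invariant under $\varrho$ and $\sigma$, and its boundary is $[\Sigma']$.

Adding a chain in $A$, we lift $w_0+\sigma w_0$ to a class $w\in H_3(B',\Sigma')$ with $\partial w=[\Sigma']$. Two such lifts differ by a class from $H_3(A)=0$. So $w$ is unique, and hence invariant under $\varrho$ and $\sigma$.

Finally, $\kappa w-w$ lies in $H_3(B')\cong H^2(B')$, which is torsion-free. It is $\varrho$-invariant and changes sign under $\kappa$. But $\kappa$ reverses the orientation of $B'$, so by Lemma~\ref{H2} it acts trivially on the $\varrho$-invariant part of $H_3(B')$. Hence $\kappa w=w$.
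\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{dims}}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{genus} and~\ref{A3}, Theorem~\ref{surg} applies to $(M',G',S',\Sigma')$. It gives a compact ACYT 6-manifold $M''$ with closed non-zero torsion and non-abelian holonomy. A group $G''$ of automorphisms of $M''$ covers the action of $G'/S'$ on $B'$. By \eqref{top}, $M''$ is simply connected and $\chi(M'')=\chi(\Sigma')=-2m$.

Since $\Sigma'$ is connected, the Gysin argument of Lemma~\ref{H2} shows that the pull-back $H^2(B';\Q)\to H^2(M'';\Q)$ is an isomorphism. Hence $b_2=m+1$ and $b_3=2+2b_2-\chi=4m+4$. By Lemma~\ref{H2}, $H^2(M'';\Q)$ contains no non-zero $G''$-invariant class.

By (F3), $M''$ is a gradient soliton and $\theta-df$ is parallel. As $\chi\ne0$, we get $\theta=df$. If $N$ were zero, $M''$ would be a compact non-K\"ahler pluriclosed CYT manifold, and these have $\chi=0$ \cite[Section~3.1]{St}. So the parallel tensor $N$ vanishes nowhere.

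The holonomy group is connected and non-abelian. Suppose that it is a proper subgroup of $SU(3)$. Then it is either conjugate to $SO(3)$ or preserves exactly one complex line. In the first case $TM''$ is the complexification of a real bundle, so $c_3=0$. In the second case the parallel line subbundle $E_1$ is $G''$-invariant. So $c_1(E_1)$ vanishes rationally, and $c_3=c_1(E_1)c_2(E_1^\perp)=0$. Both cases contradict $\chi\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dims}]
For $n=3$ use Theorem~\ref{main}. For $n\ge5$ take the product of $M''$ with K3 surfaces and quintic threefolds carrying Ricci flat K\"ahler metrics. Their Euler characteristics are $24$ and $-200$.

For $n=4$ the holonomy lies in $SU(4)\subset Spin(7)$, and a compact $Spin(7)$-manifold with closed non-zero torsion has $\chi=0$ \cite[Section~3.3]{St}. The case $n=2$ reduces to $n=4$ by taking the product with a K3 surface. For $n=1$ there are no non-zero 3-forms.

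The last assertion follows from Theorem~\ref{main} and \cite[Theorem~1.1]{St}, by which a compact four-dimensional steady soliton with $T\ne0$ is a quotient of $S^3\times S^1$.
\end{proof}

\end{document}
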